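\documentclass[10pt, letterpaper]{article}

\usepackage{amsfonts, amssymb, amsmath, amsthm, fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\rP}{\mathrm{P}}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Cl}{Cl}

\title{Trace sets of non-congruence arithmetic Fuchsian and Kleinian groups}
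\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the trace set of any arithmetic Fuchsian or Kleinian lattice contains almost every number permitted by local conditions. For almost every such number, the multiplicity is asymptotic to the multiplicity in the congruence closure of the lattice. This establishes the asymptotic length-saturation predicted by Kontorovich and Zhang for all arithmetic hyperbolic surfaces and $3$--manifolds of finite volume, including the closed ones. In each Bianchi group we also construct a finite index subgroup which misses infinitely many permitted traces.
\end{abstract}

\section{Introduction}

The closed geodesics of a finite volume hyperbolic manifold give rise to its \emph{length spectrum}, which records each length with its multiplicity, and to its \emph{length set}, which records each length once. In dimensions two and three both can be read from traces, since an isometry of complex length $z$ has trace $\pm 2\cosh(z/2)$. Much is lost by forgetting multiplicities. Leininger, McReynolds, Neumann and Reid \cite{LMNR} found manifolds with equal length sets and arbitrarily large volume ratio, and Schmutz \cite{Schmutz} found infinite families of surfaces with the trace set of a principal congruence group. Lakeland \cite{Lakeland} proved that the modular group, its subgroups $\Gamma_0(n)$ and $\Gamma(n)$, and the Bianchi groups all share their trace sets with infinitely many subgroups of finite index.

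For a congruence lattice, the traces and their multiplicities can be computed from class numbers by Eichler's theory. No such formula is available for the other arithmetic lattices, and Lakeland asks what can be said about them. Kontorovich and Zhang \cite{KZ} proposed an asymptotic local--global principle. Suppose for the moment that the arithmetic lattice $\Gamma$ is derived from a quaternion algebra over a number field $k$. Call an integer of $k$ \emph{admissible} if it is congruent to a trace of $\Gamma$ modulo every non-zero ideal, and its images at the ramified real places lie in $(-2,2)$. (The definition for a general arithmetic lattice is in Section \ref{prelims}.) Their Asymptotic Length-Saturation Conjecture, which also concerns subgroups of infinite index, predicts that almost every admissible number is a trace. They proved this for Zariski dense subgroups of the modular group which contain a parabolic element. In that setting, as in Lakeland's, parabolic elements supply arithmetic progressions of traces. Cocompact groups have no such elements.

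We prove the principle for all arithmetic lattices. Throughout, $r=1$ for Fuchsian groups and $r=2$ for Kleinian groups. The number of admissible $t$ with $|t|\le T$ has order of magnitude $T^r$.

\begin{theorem}\label{mainthm}
Let $\Gamma$ be an arithmetic lattice in $\PSL_2(\R)$ or $\PSL_2(\C)$. Then all but $o(T^r)$ of the admissible numbers $t$ with $|t|\le T$ are traces of $\Gamma$.
\end{theorem}

We also determine the multiplicities. The \emph{congruence closure} of $\Gamma$ is the smallest congruence lattice containing it. Let $m_\Gamma(t)$ be the number of conjugacy classes of trace $\pm t$, each weighted by its primitive length as in the Selberg trace formula.

\begin{theorem}\label{multthm}
Let $\Gamma$ be an arithmetic lattice in $\PSL_2(\R)$ or $\PSL_2(\C)$, with congruence closure $\Delta$, and let $\epsilon>0$. Then all but $o(T^r)$ of the admissible $t$ with $|t|\le T$ satisfy
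\[ |m_\Gamma(t)-m_\Delta(t)|<\epsilon\, m_\Delta(t). \]
\end{theorem}

Thus an arithmetic manifold has asymptotically the same length spectrum as its congruence closure at almost every length, whatever the ratio of their volumes. To our knowledge this is new even for subgroups of the modular group.

Both theorems come from a Chebotarev theorem for the closed geodesics of a single length. For a class function $f$ on $\Delta$, let $m_\Delta(f;t)$ be the weighted sum of $f$ over the classes of trace $\pm t$. The sum of $m_\Delta(t)$ over $|t|\le T$ is asymptotic to $T^{2r}/r$.

\begin{theorem}\label{general}
Let $\Delta$ be a congruence lattice in $\PSL_2(\R)$ or $\PSL_2(\C)$. Let $\psi$ be the character of an irreducible representation of $\Delta$ whose kernel has finite index and is not a congruence subgroup. Then
\[ \sum_{|t|\le T}|m_\Delta(\psi;t)|=o(T^{2r}). \]
\end{theorem}

The usual Chebotarev theorem for closed geodesics is this statement without the absolute values.

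We prove Theorem \ref{general} in Section \ref{hecke}. Hecke operators act on the characters of $\Delta$, and they move geodesics without changing their traces. We show that a non-congruence character has infinitely many mutually orthogonal Hecke translates, and then average over these. The idea that Hecke operators detect congruence subgroups, through the congruence subgroup property of $S$--arithmetic groups, is due to Serre and Thompson \cite{Thompson}; see also \cite{Berger, CDT}. Moving geodesics of one discriminant by split primes goes back to Linnik \cite{Linnik}. For cocompact groups the congruence subgroup property is not available in general for finite $S$, so we use a theorem of Prasad and Rapinchuk \cite{PR} in which $S$ is infinite. Theorems \ref{mainthm} and \ref{multthm} are deduced in Section \ref{traces}.

Our method gives no rate of decay, and it does not apply to subgroups of infinite index. In Section \ref{bianchisection} we show that the exceptional set cannot be dispensed with, because of a reciprocity obstruction of the kind found in other local--global problems in \cite{HKRS, RS}.

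\begin{theorem}\label{bianchi}
Every Bianchi group has a finite index subgroup $\Gamma$ such that, for some $c>0$ and all large $T$, at least $cT$ admissible numbers $t$ with $|t|\le T$ are not traces of $\Gamma$.
\end{theorem}

\section{Preliminaries}\label{prelims}

General references for this section are \cite{MR} and \cite{Voight}. Let $G$ be $\PSL_2(\R)$ or $\PSL_2(\C)$. Let $k$ be a number field with ring of integers $\fo$, and let $B$ be a quaternion algebra over $k$ which splits at exactly one archimedean place $v_0$. The place $v_0$ is real if $r=1$ and complex if $r=2$, and the other archimedean places are real. Fix a maximal order $\cO$. Write $B^1$ for the group of elements of reduced norm $1$, and $B^+$ for the group of those with totally positive reduced norm. The place $v_0$ gives a homomorphism $\rP\colon B^+\to G$ with kernel $k^*$, and $\rP(b)$ has trace $\pm\trd b/\sqrt{\nrd b}$. Up to conjugacy, the arithmetic lattices in $G$ are the groups commensurable with some $\rP(\cO^1)$, and any such group lies in $\rP(B^+)$.

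We write $\hat k$ and $\hat B$ for the finite adeles of $k$ and $B$. By strong approximation, $B^1$ is dense in $\hat B^1$. For a compact open subgroup $V=\prod V_\fp$ of $\hat B^*$, put $\Lambda(V)=\rP(B^1\cap V)$. An arithmetic lattice is a \emph{congruence lattice} if it contains some $\Lambda(V)$. An arithmetic lattice $\Gamma$ acts on $\hat B^*$ by conjugation, and every $V$ has a finite orbit, so $\Gamma$ normalizes arbitrarily small $V$. As these $V$ shrink, the lattices $\Gamma\Lambda(V)$ decrease and stabilize. The limit is the congruence closure of $\Gamma$.

Until the end of Section \ref{traces} we fix the following data:
\begin{itemize}
\item a congruence lattice $\Delta$;
\item a subgroup $V$, normalized by $\Delta$, such that $\Lambda=\Lambda(V)$ lies in $\Delta$, and we put $U=V\cap\hat B^1$;
\item representatives $\delta_1,\ldots,\delta_s\in B^+$ for $\Delta/\Lambda$;
\item a finite set $S$ of primes, containing those above $2$ and those ramified in $B$, such that for $\fp\notin S$ the group $V_\fp=\cO_\fp^*\cong \mathrm{GL}_2(\fo_\fp)$ contains every $\delta_i$.
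\end{itemize}
Implied constants may depend on these data. Commutators have reduced norm $1$, so
\begin{equation}\label{comm}
v\delta v^{-1}\in\delta U\qquad\text{whenever } v\in V \text{ and } \rP(\delta)\in\Delta .
\end{equation}
Let $\Cl$ be the finite group $\hat k^*/k^*_+\nrd(V)$, where $k_+^*$ denotes the totally positive elements, and let $H/k$ be its class field. Strong approximation and the Hasse--Schilling norm theorem give
\begin{equation}\label{eichler}
y\in B^+V\qquad\text{for every } y\in\hat B^* \text{ such that $\nrd y$ is trivial in } \Cl .
\end{equation}

\noindent {\bf Definition.} An element $x\in k$ is \emph{admissible for $\delta_i$} if $x\in\trd(\delta_iU)$ and $x^2<4\nrd\delta_i$ at every archimedean place other than $v_0$. The numbers $t=\pm x/\sqrt{\nrd\delta_i}$ obtained in this way are called \emph{admissible} for $\Delta$, and for every lattice with congruence closure $\Delta$.

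By strong approximation, the set of admissible $t$ does not depend on the choices made. It contains the traces of all loxodromic elements, a term which here includes hyperbolic elements. If $\Gamma<\rP(\cO^1)$, then the preimages of $\Gamma$ and $\Delta$ in $\cO^1$ have the same closure in $\hat B^1$, and we recover the definition in the introduction. The set $\trd(\delta_iU_\fp)$ is $\fo_\fp$ for $\fp\notin S$, and is compact with non-empty interior for $\fp\in S$. Counting lattice points, as in \eqref{lattice} below, shows that the number of admissible $t$ with $|t|\le T$ lies between two positive multiples of $T^r$ for large $T$.

The centralizer of a loxodromic element $\gamma$ in a lattice $\Gamma$ is the product of an infinite cyclic group $\langle\gamma_0\rangle$ and a finite group, of order $e$ say. Put $w_\Gamma(\gamma)=\ell(\gamma_0)/e$, where $\ell$ is translation length. For a class function $f$ on $\Gamma$, set
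\[ m_\Gamma(f;t)=\sum_{[\gamma]}w_\Gamma(\gamma)f(\gamma),\qquad m_\Gamma(t)=m_\Gamma(1;t), \]
where the sum is over the loxodromic conjugacy classes of trace $\pm t$. Sums over $t$ are always taken up to sign. The weight $w_\Gamma(\gamma)$ is proportional to the covolume of the centralizer. So if $\Gamma$ has finite index in $\Delta$, the formula for an induced class function gives
\begin{equation}\label{induction}
m_\Gamma(f;t)=m_\Delta(\Ind_\Gamma^\Delta f;t).
\end{equation}

For class functions which factor through a finite quotient of $\Delta$, let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ be the usual inner product and norm. The Chebotarev form of the prime geodesic theorem (see \cite{Sarnak}, and \cite{Hejhal, Friedman} for the twisted trace formulas which imply it) states that for any such $f$,
\begin{equation}\label{pgt}
\sum_{|t|\le T}m_\Delta(f;t)=\big(\langle f,1\rangle+o(1)\big)\frac{T^{2r}}{r}.
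\end{equation}

Finally, for a set $\Sigma$ of primes disjoint from $S$, let $U[1/\Sigma]$ be the group of $b\in\hat B^1$ with $b_\fp\in U_\fp$ for all $\fp\notin\Sigma$. Put $\tilde\Lambda[1/\Sigma]=B^1\cap U[1/\Sigma]$ and $\tilde\Lambda=B^1\cap U$. We use the following case of the theorem of Prasad and Rapinchuk \cite{PR} that the congruence kernel is trivial when the set of inverted places almost contains a generalized arithmetic progression. Their hypothesis on the normal subgroups of $B^1$ was proved for quaternion algebras by Margulis \cite{Margulis}.

\begin{theorem}[Prasad--Rapinchuk]\label{csp}
Suppose that $\Sigma$ contains all but finitely many of the primes which split completely in some finite Galois extension of $k$. Then every finite index subgroup of $\tilde\Lambda[1/\Sigma]$ contains the intersection of $B^1$ with an open subgroup of $U[1/\Sigma]$.
\end{theorem}

\section{Hecke operators}\label{hecke}

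In this section we prove Theorem \ref{general}. Let $\cP$ be the set of primes $\fp\notin S$ which split completely in $H$. For $\fp\in\cP$, let $\Delta[1/\fp]$ be the group $\Delta\cdot\rP(\tilde\Lambda[1/\fp])$.

\begin{lemma}\label{amalgam}
For each $\fp\in\cP$ there is an element $g=g_\fp\in G$ such that the groups $\Delta_\fp=\Delta\cap g\Delta g^{-1}$ and $\Delta'_\fp=g^{-1}\Delta_\fp g$ have the following properties.
\begin{enumerate}
\item $\Delta[1/\fp]$ is the amalgamated product of $\Delta$ and $g^{-1}\Delta g$ over $\Delta_\fp'$.
\item $\Delta_\fp$ and $\Delta_\fp'$ are conjugate in $\Delta$, and $\Delta$ acts doubly transitively on $\Delta/\Delta_\fp$, which has $\Nm\fp+1$ elements.
\item If $N$ is a normal subgroup of finite index in $\Delta$, then $N\Delta_\fp=N\Delta_\fp'=\Delta$ for all but finitely many $\fp\in\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varpi$ be a uniformizer at $\fp$, and let $y\in\hat B^*$ be $\mathrm{diag}(\varpi,1)$ at $\fp$ and $1$ elsewhere. By \eqref{eichler}, $y\in bV$ for some $b\in B^+$. Put $g=\rP(b)$. Since $b\in V_\fq$ for every $\fq\ne\fp$, it normalizes $\tilde\Lambda[1/\fp]$, and by \eqref{comm} it commutes with $\Delta$ modulo this group. Hence $g$ normalizes $\Delta[1/\fp]$.

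Let $o$ be the vertex of the Bruhat--Tits tree of $B_\fp$ which corresponds to $\cO_\fp$. Its stabilizer in $\Delta[1/\fp]$ is $\Delta$. The vertices $go$ and $g^{-1}o$ are adjacent to $o$, and their stabilizers are $g\Delta g^{-1}$ and $g^{-1}\Delta g$. The group $\Delta[1/\fp]$ acts without inversions. It is transitive on edges, because $\tilde\Lambda[1/\fp]$ is dense in $\SL_2(k_\fp)$. This gives (1), by \cite[I.4.1]{Trees}.

The groups $\Delta_\fp$ and $\Delta_\fp'$ are the stabilizers in $\Delta$ of neighbors of $o$. By strong approximation, $\Lambda$ acts on these neighbors as $\PSL_2(\fo/\fp)$ acts on the projective line, which gives (2). The image of $N\cap\Lambda$ in $\PSL_2(\fo/\fp)$ is a normal subgroup of bounded index. For large $\Nm\fp$ it is therefore the whole of this simple group, which gives (3).
\end{proof}

Let $\pi$ be an irreducible representation of $\Delta$ with finite image $F$ and character $\psi$. Define a representation $\pi^g$ of $\Delta_\fp$ by $\pi^g(\gamma)=\pi(g^{-1}\gamma g)$. Let $T_\fp\psi$ be the character of $\Ind_{\Delta_\fp}^\Delta\pi^g$, which again has finite image. By Lemma \ref{amalgam}(2), the permutation character of $\Delta$ on $\Delta/\Delta_\fp$ or on $\Delta/\Delta_\fp'$ is $1+\St_\fp$, where $\St_\fp$ is irreducible of degree $\Nm\fp$. Since $|T_\fp\psi|\le\psi(1)(1+\St_\fp)$ pointwise, we have
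\begin{equation}\label{normbound}
\|T_\fp\psi\|^2\le 2\psi(1)^2 .
\end{equation}
Conjugation by $g$ preserves traces and weights. Applying \eqref{induction} twice, we obtain for every $t$ the identity
\begin{equation}\label{key}
m_\Delta(T_\fp\psi;t)=m_{\Delta_\fp'}(\psi;t)=m_\Delta(\psi;t)+m_\Delta(\psi\St_\fp;t).
\end{equation}

\noindent {\bf Definition.} A prime $\fp\in\cP$ is \emph{removable} for $\pi$ if $\pi\colon\Delta\to F$ extends to a homomorphism $\Delta[1/\fp]\to F$.

\begin{lemma}\label{gluing}
If all but finitely many primes of $\cP$ are removable for $\pi$, then the kernel of $\pi$ is a congruence lattice.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of removable primes. The homomorphism $\phi=\pi\circ\rP\colon\tilde\Lambda\to F$ has an extension $\phi_\fp\colon\tilde\Lambda[1/\fp]\to F$ for each $\fp\in\Sigma$. We will show that $\phi$ extends to $\tilde\Lambda[1/\Sigma]$. Theorem \ref{csp}, applied to the kernel of this extension, then proves the lemma.

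Let $\mathcal G$ be the completion of $B^1$ in the topology defined by the finite index subgroups of $\tilde\Lambda$. As in \cite{Serre, PR}, there is an exact sequence
\[ 1\longrightarrow C\longrightarrow\mathcal G\longrightarrow\hat B^1\longrightarrow1, \]
where $C$ is the congruence kernel. The closure $K$ of $\tilde\Lambda$ in $\mathcal G$ is its profinite completion, and is the preimage of $U$. The closure $K_\fp$ of $\tilde\Lambda[1/\fp]$ is the preimage of $U[1/\fp]$. The groups $K_\fp$ with $\fp\in\Sigma$ generate the preimage $K_\Sigma$ of $U[1/\Sigma]$. The maps $\phi$ and $\phi_\fp$ extend continuously to $K$ and $K_\fp$. The group $C\cap\ker\phi$ equals $C\cap\ker\phi_\fp$, so it is normal in every $K_\fp$, and hence in $K_\Sigma$. We divide all these groups by it, keeping the same notation. Now $C$ is finite and meets $\ker\phi_\fp$ trivially.

Thus $\ker\phi_\fp$ maps isomorphically onto a finite index subgroup of $U[1/\fp]$. The factor $\SL_2(k_\fp)$ of $U[1/\fp]$ has no proper subgroup of finite index, so it lifts to a subgroup $R_\fp<\ker\phi_\fp$. This subgroup is normal in $K_\fp$, and $K_\fp=R_\fp K$. Since $R_\fp\cap C=1$, it commutes with $C$.

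Let $\fp\neq\fq$ and $z\in R_\fq$. For $z'\in R_\fp$, the commutator $[z',z]$ lies in $C$, and so commutes with $R_\fp$. Hence $z'\mapsto[z',z]$ is a homomorphism from $R_\fp$ to a finite group, and must be trivial. So the groups $R_\fp$ commute with one another. The group $R$ which they generate is normalized by $K$, and $K_\Sigma=RK$.

Suppose that a finite product $\prod z_\fp$, with $z_\fp\in R_\fp$, lies in $K$. Then each $z_\fp$ maps into $U_\fp$, so $z_\fp\in K$ and $\phi(z_\fp)=\phi_\fp(z_\fp)=1$. Therefore $\phi$ is trivial on $R\cap K$, and it extends to a homomorphism on $K_\Sigma$ which is trivial on $R$. Restricting to $\tilde\Lambda[1/\Sigma]$ gives the required extension.
\end{proof}

\begin{lemma}\label{orthogonal}
If the kernel of $\pi$ is not a congruence lattice, then there are primes $\fp_1,\fp_2,\ldots$ in $\cP$, with distinct norms, such that the characters $T_{\fp_i}\psi$ are mutually orthogonal.
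\end{lemma}

\begin{proof}
Suppose that $\fp_1,\ldots,\fp_n$ have been chosen, where $n\geq0$. Let $N$ be the intersection of the kernels of $\pi$ and of the representations with characters $T_{\fp_1}\psi,\ldots,T_{\fp_n}\psi$. By Lemmas \ref{gluing} and \ref{amalgam}(3), there is a prime $\fp\in\cP$, of larger norm than those already chosen, which is not removable and satisfies $N\Delta_\fp=N\Delta_\fp'=\Delta$.

Let $\sigma$ be an irreducible constituent of an earlier $T_{\fp_i}\psi$, and suppose that it occurs in $T_\fp\psi$. By the choice of $\fp$, we have $\sigma(\Delta_\fp)=\sigma(\Delta)$ and $\pi^g(\Delta_\fp)=F$. So $\sigma|_{\Delta_\fp}$ and $\pi^g$ are irreducible, and by Frobenius reciprocity they are isomorphic. After a change of basis they are equal, and then $\sigma(\Delta)=F$. The homomorphism $\gamma\mapsto\sigma(g\gamma g^{-1})$ from $g^{-1}\Delta g$ to $F$ agrees with $\pi$ on $\Delta_\fp'$. By Lemma \ref{amalgam}(1), $\fp$ is removable, which is a contradiction. Hence we may take $\fp_{n+1}=\fp$.
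\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Fix $n$, take the first $n$ primes from Lemma \ref{orthogonal}, and put
\[ f=\sum_{i=1}^nT_{\fp_i}\psi-\psi\sum_{i=1}^n\St_{\fp_i}. \]
This class function factors through a finite quotient of $\Delta$. By \eqref{key},
\[ m_\Delta(f;t)=n\,m_\Delta(\psi;t)\qquad\text{for every } t. \]
The irreducible characters $\St_{\fp_i}$ have distinct degrees, so they are orthonormal. Lemma \ref{orthogonal} and \eqref{normbound} now give
\[ \|f\|\le\sqrt{2n}\,\psi(1)+\sqrt n\,\psi(1)\le3\sqrt n\,\psi(1). \]
We apply \eqref{pgt} to $|f|$, and use $\langle|f|,1\rangle\le\|f\|$, to obtain
\[ \sum_{|t|\le T}|m_\Delta(\psi;t)|\le\frac1n\sum_{|t|\le T}m_\Delta(|f|;t)\le\left(\frac{3\psi(1)}{\sqrt n}+o(1)\right)\frac{T^{2r}}{r}. \]
Letting first $T$ and then $n$ tend to infinity proves the theorem.
\end{proof}

\section{Trace sets}\label{traces}

Theorem \ref{general} controls the traces when they are weighted by multiplicity. To count them without weights, we need to know that $m_\Delta(t)$ is rarely small. This uses only class numbers and a standard mean square estimate; for the modular group, more precise results are due to Peter \cite{Peter}.

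Fix one of the representatives $\delta=\delta_i$, and put $\nu=\nrd\delta$. The elements admissible for $\delta$ lie in a fractional ideal $\fa$ supported on $S$. For $x\in\fa$ write
\[ D=x^2-4\nu,\qquad E=k(\sqrt D). \]
For $\fp\notin S$, let $\chi_x(\fp)\in\{0,\pm1\}$ be the quadratic residue symbol of $D$ modulo $\fp$. When $D$ is not a square, the function $L(s,\chi_x)=\prod_{\fp\notin S}(1-\chi_x(\fp)\Nm\fp^{-s})^{-1}$ is the $L$--function of the quadratic character $\chi_E$ of $E/k$, with the Euler factors at $S$ and at the divisors of $D$ removed. Let $\Nm_S(D)$ be the norm of the part of the ideal $(D)$ which is prime to $S$.

\begin{lemma}\label{classnumber}
Let $x$ be admissible for $\delta$, let $t=x/\sqrt\nu$, and suppose that $|t|>2$ and $E\not\subset H$. Then
\[ m_\Delta(t)\gg\Nm_S(D)^{1/2}L(1,\chi_x). \]
\end{lemma}

\begin{proof}
For each prime $\fp$, choose $\gamma_\fp\in\delta U_\fp$ of reduced trace $x$. For $\fp\notin S$ we take the companion matrix of $X^2-xX+\nu$. These elements, together with the archimedean condition in the definition of admissibility, show that $E$ embeds in $B$ at every place. So we may regard $E$ as a subfield $k(\gamma)$ of $B$, where $\trd\gamma=x$ and $\nrd\gamma=\nu$. By the Skolem--Noether theorem there is $y\in\hat B^*$ with $y_\fp^{-1}\gamma y_\fp=\gamma_\fp$ for all $\fp$. Let $R$ be the order of $E$ which is maximal at the primes of $S$ and equals $\fo_\fp[\gamma]$ at the others. Then $E_\fp\cap y_\fp\cO_\fp y_\fp^{-1}=R_\fp$ for $\fp\notin S$.

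Since $E\not\subset H$, class field theory shows that the norm maps $\hat E^*$ onto $\Cl$. The set $A$ of $a\in\hat E^*$ for which $\nrd(ay)$ is trivial in $\Cl$ is therefore a coset of a subgroup of index $|\Cl|$. For $a\in A$, use \eqref{eichler} to write $ay=bv$ with $b\in B^+$ and $v\in V$, and put
\[ \gamma_a=b^{-1}\gamma b=v(y^{-1}\gamma y)v^{-1}. \]
By \eqref{comm}, $\gamma_a\in B\cap\delta U=\delta\tilde\Lambda$. Thus $\rP(\gamma_a)$ is a loxodromic element of $\Delta$ with trace $\pm t$.

Let $W$ be the subgroup of $\hat B^*$ generated by $V$, $\hat k^*$ and the $\delta_j$. It is compact modulo $\hat k^*$. Let $J$ be the subgroup of $\hat E^*$ whose component is $k_\fp^*R_\fp^*$ for $\fp\notin S$, and is the largest subgroup of $E_\fp^*$ which is compact modulo $k_\fp^*$ for $\fp\in S$. Then
\[ \hat E^*\cap yWy^{-1}\subset J,\qquad [J:\hat k^*\hat R^*]\le2^{|S|}. \]
In particular, the image of $J$ in $\Pic(R)=\hat E^*/E^*\hat R^*$ has bounded order.

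Suppose that $a'y=b'v'$ for a second element $a'\in A$, and that $\rP(\gamma_a)$ and $\rP(\gamma_{a'})$ are conjugate in $\Delta$. As $\gamma_a$ and $\gamma_{a'}$ have the same non-zero reduced trace, $\gamma_{a'}=h^{-1}\gamma_ah$ for some $h$ with $\rP(h)\in\Delta$. Then $c=b'h^{-1}b^{-1}$ commutes with $\gamma$, so $c\in E^*$, and
\[ a^{-1}c^{-1}a'=y(v^{-1}hv')y^{-1}\in J. \]
The image of $A$ in $\Pic(R)$ has at least $|\Pic(R)|/|\Cl|$ elements. Hence the $\gamma_a$ represent $\gg|\Pic(R)|$ conjugacy classes of $\Delta$.

The same computation with $a'=a$ shows that conjugation by $b$ carries the centralizer of $\rP(\gamma_a)$ in $\Delta$ into $(E^*\cap J)/k^*$. This group contains $R^*/\fo^*$ with bounded index, and has torsion of bounded order. The group $R^*/\fo^*$ has rank one, because $v_0$ is the only archimedean place which splits in $E$. The least positive translation length in it is comparable to the regulator $\Reg(R)$. So $w_\Delta(\rP(\gamma_a))\gg\Reg(R)$, and
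\[ m_\Delta(t)\gg|\Pic(R)|\Reg(R). \]
If $\ff$ is the conductor of $R$ and $\mathfrak d$ is the discriminant of $E/k$, the class number formula gives
\[ |\Pic(R)|\Reg(R)\asymp\Nm(\ff^2\mathfrak d)^{1/2}L(1,\chi_E)\prod_{\fp\mid\ff}\left(1-\frac{\chi_E(\fp)}{\Nm\fp}\right). \]
Outside $S$ the ideal $\ff^2\mathfrak d$ agrees with $(D)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{rarelysmall}
For every $\epsilon>0$ there is $\eta>0$ such that, for large $T$, all but $\epsilon T^r$ of the admissible $t$ with $|t|\le T$ satisfy $m_\Delta(t)\ge\eta T^r$.
\end{lemma}

\begin{proof}
It suffices to treat one representative $\delta$. Let $X_T$ be the set of $x\in\fa$ such that $|x/\sqrt\nu|\le T$ at $v_0$, and $x^2<4\nu$ at the other archimedean places. Put $Q=T^r$ and $n=[k:\Q]$. There is a constant $c_0>0$ such that, for each ideal $\mathfrak m$ with $\Nm\mathfrak m\le Q$, every coset of $\fa\mathfrak m$ in $\fa$ contains
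\begin{equation}\label{lattice}
c_0\frac{Q}{\Nm\mathfrak m}+O\left(\Big(\frac{Q}{\Nm\mathfrak m}\Big)^{1-1/n}\right)
\end{equation}
elements of $X_T$. Indeed, after multiplying by a suitable element of $k^*$, the ideal $\fa\mathfrak m$ belongs to a fixed finite set and the region has all its dimensions comparable. The same argument applies when the intervals at the other archimedean places are replaced by fixed subintervals. We now discard three subsets of $X_T$.

\emph{Small discriminants.} By \eqref{lattice} and the preceding sentence, after discarding an arbitrarily small proportion of $X_T$ we may assume that $|D|\gg T^2$ at $v_0$, and that $D$ is bounded away from $0$ at the primes of $S$ and at the other archimedean places. The product formula then gives $\Nm_S(D)\gg Q^2$, with a constant depending on the proportion discarded.

\emph{Exceptional fields.} The element $D$ is a square for only finitely many $x$. Any given quadratic extension $E$ arises from $O(\log T)$ of the remaining $x$ with $|x/\sqrt\nu|>2$, uniformly in $E$. To see this, note that $(x+\sqrt D)/2$ has norm $\nu$ and bounded denominator. It therefore lies in one of boundedly many cosets of the group of units of relative norm $1$. This group has rank one and bounded torsion, and its regulator is bounded below because the degree of $E$ is fixed.

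So we may discard the $x$ for which $E\subset H$. The conductors of the characters $\chi_E$ have norm $O(Q^2)$. By the classical zero-free region and the theorem of Landau and Page (see \cite[Chapter 5]{IK}), there is $c_1>0$ such that at most one of the functions $L(s,\chi_E)$ vanishes in the region $\mathrm{Re}\,s>1-c_1/\log Q$, $|\mathrm{Im}\,s|\le1$. We discard this field too. For the others, the logarithmic derivative of $L(s,\chi_E)$ is $O(\log Q)$ on the interval $[1,1+1/\log Q]$, and so
\[ \log L(1,\chi_E)=\log L(1+1/\log Q,\chi_E)+O(1)=\sum_{\Nm\fp\le Q^{1/4}}\frac{\chi_E(\fp)}{\Nm\fp}+O(1). \]
Only boundedly many primes of norm greater than $Q^{1/4}$ divide $D$. Hence
\[ \log L(1,\chi_x)=s(x)+O(1),\qquad\text{where } s(x)=\sum_{\fp\notin S,\ \Nm\fp\le Q^{1/4}}\frac{\chi_x(\fp)}{\Nm\fp}. \]

\emph{Large values of $s(x)$.} For $\fp\notin S$, the sum of $\chi_x(\fp)$ over the residues $x$ modulo $\fp$ is $-1$. So for distinct primes $\fp$ and $\fq$ occurring in $s(x)$, the estimate \eqref{lattice} shows that the mean of $\chi_x(\fp)\chi_x(\fq)$ over $X_T$ is
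\[ \frac{1}{\Nm(\fp\fq)}+O(Q^{-1/(2n)}). \]
It follows that the mean of $s(x)^2$ over $X_T$ is $O(1)$. By Chebyshev's inequality, after discarding an arbitrarily small proportion of $X_T$ we may assume that $s(x)$ is bounded, and thus that $L(1,\chi_x)\gg1$.

For the admissible $x$ which remain, Lemma \ref{classnumber} gives $m_\Delta(t)\gg Q$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{mainthm} and \ref{multthm}]
Let $\Delta$ be the congruence closure of $\Gamma$. For arbitrarily small $V'$ we have $\Lambda(V')\Gamma=\Delta$, so $\Lambda(V')$ acts transitively on $\Delta/\Gamma$. Hence the permutation character $\Ind_\Gamma^\Delta1$ is the sum of the trivial character and of irreducible characters whose kernels are not congruence subgroups. By \eqref{induction} and Theorem \ref{general},
\[ \sum_{|t|\le T}|m_\Gamma(t)-m_\Delta(t)|=o(T^{2r}). \]
For fixed $\epsilon,\eta>0$, it follows that only $o(T^r)$ values of $t$ with $|t|\le T$ satisfy both
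\[ m_\Delta(t)\ge\eta T^r\qquad\text{and}\qquad|m_\Gamma(t)-m_\Delta(t)|\ge\epsilon\,m_\Delta(t). \]
By Lemma \ref{rarelysmall}, the admissible $t$ which fail the first inequality form an arbitrarily small proportion when $\eta$ is small. This proves Theorem \ref{multthm}. Taking $\epsilon=1$ shows that $m_\Gamma(t)>0$ for all but $o(T^r)$ admissible $t$, which is Theorem \ref{mainthm}.
\end{proof}

\noindent {\bf Remark.} The same deduction applies to any finite quotient $F$ of $\Delta$. Let $F_0$ be the image in $F$ of a sufficiently small $\Lambda(V')$, so that $F/F_0$ is the largest congruence quotient of $F$. If a class function on $F$ has mean zero on each coset of $F_0$, then it is a combination of characters to which Theorem \ref{general} applies. So for almost every admissible $t$, the Frobenius classes in $F$ of the geodesics of trace $t$ are equidistributed, subject only to their distribution in $F/F_0$.

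\section{Bianchi groups}\label{bianchisection}

Let $\cO_d$ be the ring of integers of $k=\Q(\sqrt{-d})$, and let $\Gamma(8)<\SL_2(\cO_d)$ be the principal congruence subgroup of level $8$. Kubota \cite{Kubota} proved that the quadratic residue symbol defines a homomorphism
\[ \kappa\colon\Gamma(8)\to\{\pm1\},\qquad \kappa\begin{pmatrix}a&b\\c&e\end{pmatrix}=\left(\frac ce\right), \]
where the symbol is taken to be $1$ if $c=0$, and that the kernel of $\kappa$ contains no congruence subgroup. By Theorem \ref{general}, the values of $\kappa$ cancel for almost every trace. For some traces, however, $\kappa$ is constant.

\begin{lemma}\label{reciprocity}
If $\gamma\in\Gamma(8)$ has trace $2+u^2$ with $u\in\cO_d$, then $\kappa(\gamma)=1$.
\end{lemma}

\begin{proof}
We may assume that $c\ne0$. Since $ae\equiv1$ modulo $c$, we have
\[ eu^2=e(a+e-2)\equiv(e-1)^2\pmod c. \]
Let $\fp$ be an odd prime dividing $c$. If $\fp\nmid u$, this congruence shows that $e$ is a square modulo $\fp$. If $\fp\mid u$, it shows that $e\equiv1$ modulo $\fp$. In both cases the Hilbert symbol $(c,e)_\fp$ is trivial. It is also trivial at the primes above $2$, where $e\equiv1\pmod 8$ is a square, at the odd primes not dividing $ce$, and at the complex place. By Hilbert reciprocity, $\kappa(\gamma)=\prod_{\fp\mid e}(c,e)_\fp=1$.
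\end{proof}

\begin{proof}[Proof of Theorem \ref{bianchi}]
Let $\Delta$ be the group of $\gamma\in\Gamma(8)$ such that $\gamma\equiv\theta(\gamma)I$ modulo $5$ for some sign $\theta(\gamma)$. It embeds in $\PSL_2(\cO_d)$, and $\theta$ is a congruence character of $\Delta$. Let
\[ \Gamma=\{\gamma\in\Delta\mid\kappa(\gamma)=\theta(\gamma)\}. \]
This subgroup has index $2$ in $\Delta$ and is not a congruence subgroup, so its congruence closure is $\Delta$.

Take $u\in136+200\,\cO_d$ and $t=2+u^2$. Then $u\equiv0$ modulo $8$, and $t=-2-25z$ for some $z\in\cO_d$, because $136^2+4=25\cdot740$. The matrices
\[ \begin{pmatrix}1+u^2&u\\u&1\end{pmatrix},\qquad-\begin{pmatrix}1+25z&5z\\5&1\end{pmatrix} \]
have determinant $1$ and trace $t$. The first is congruent to $I$ modulo $8$, and the second to $-I$ modulo $5$. Using the first at the primes above $2$ and the second at all other primes, we see that $t$ is admissible.

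Suppose that $\gamma\in\Delta$ has trace $\pm t$. Reduction modulo $8$ shows that its trace is $t$. Reduction modulo $5$ then gives $\theta(\gamma)=-1$, while $\kappa(\gamma)=1$ by Lemma \ref{reciprocity}. Thus $\gamma\notin\Gamma$, and $t$ is not a trace of $\Gamma$. For large $T$, the number of such $t$ with $|t|\le T$ is at least a constant multiple of $T$.
\end{proof}

This construction needs the field $k$ to be totally imaginary, and we know of no similar obstruction for Fuchsian groups.

\medskip
\noindent {\bf Question.} Does an arithmetic Fuchsian lattice have only finitely many admissible numbers which are traces of its congruence closure but not of the lattice itself?

\begin{thebibliography}{99}

\bibitem{Berger}
G.~Berger, \emph{Hecke operators on noncongruence subgroups}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{319} (1994), 915--919.

\bibitem{CDT}
F.~Calegari, V.~Dimitrov, and Y.~Tang, \emph{The unbounded denominators conjecture}, J. Amer. Math. Soc. \textbf{38} (2025).

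\bibitem{Friedman}
J.~S. Friedman, \emph{The Selberg trace formula and Selberg zeta-function for cofinite Kleinian groups with finite-dimensional unitary representations}, Math. Z. \textbf{250} (2005), 939--965.

\bibitem{HKRS}
S.~Haag, C.~Kertzer, J.~Rickards, and K.~E. Stange, \emph{The local-global conjecture for Apollonian circle packings is false}, Ann. of Math. (2) \textbf{200} (2024), 749--770.

\bibitem{Hejhal}
D.~A. Hejhal, \emph{The Selberg trace formula for $\PSL(2,\R)$}, vols. 1 and 2, Lecture Notes in Mathematics 548 and 1001, Springer, 1976 and 1983.

\bibitem{IK}
H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, AMS Colloquium Publications 53, 2004.

\bibitem{KZ}
A.~Kontorovich and X.~Zhang, \emph{On length sets of subarithmetic hyperbolic manifolds}, arXiv:2201.10955.

\bibitem{Kubota}
T.~Kubota, \emph{Ein arithmetischer Satz \"uber eine Matrizengruppe}, J. Reine Angew. Math. \textbf{222} (1966), 55--57.

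\bibitem{Lakeland}
G.~S. Lakeland, \emph{Equivalent trace sets for arithmetic Fuchsian groups}, arXiv:1312.7771.

\bibitem{LMNR}
C.~J. Leininger, D.~B. McReynolds, W.~D. Neumann, and A.~W. Reid, \emph{Length and eigenvalue equivalence}, Int. Math. Res. Not. IMRN (2007), no.~24, Art. ID rnm135.

\bibitem{Linnik}
Yu.~V. Linnik, \emph{Ergodic properties of algebraic fields}, Springer, 1968.

\bibitem{MR}
C.~Maclachlan and A.~W. Reid, \emph{The arithmetic of hyperbolic $3$--manifolds}, Graduate Texts in Mathematics 219, Springer, 2003.

\bibitem{Margulis}
G.~A. Margulis, \emph{On the multiplicative group of a quaternion algebra over a global field}, Soviet Math. Dokl. \textbf{21} (1980), 780--784.

\bibitem{Peter}
M.~Peter, \emph{The correlation between multiplicities of closed geodesics on the modular surface}, Comm. Math. Phys. \textbf{225} (2002), 171--189.

\bibitem{PR}
G.~Prasad and A.~S. Rapinchuk, \emph{On the congruence kernel for simple algebraic groups}, Proc. Steklov Inst. Math. \textbf{292} (2016), 216--246.

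\bibitem{RS}
J.~Rickards and K.~E. Stange, \emph{Reciprocity obstructions in semigroup orbits in $\SL(2,\Z)$}, arXiv:2401.01860.

\bibitem{Sarnak}
P.~Sarnak, \emph{Prime geodesic theorems}, Ph.D. thesis, Stanford University, 1980.

\bibitem{Schmutz}
P.~Schmutz, \emph{Arithmetic groups and the length spectrum of Riemann surfaces}, Duke Math. J. \textbf{84} (1996), 199--215.

\bibitem{Serre}
J.-P. Serre, \emph{Le probl\`eme des groupes de congruence pour $\SL_2$}, Ann. of Math. (2) \textbf{92} (1970), 489--527.

\bibitem{Trees}
J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem{Thompson}
J.~G. Thompson, \emph{Hecke operators and noncongruence subgroups} (including a letter from J.-P. Serre), Group theory (Singapore, 1987), de Gruyter, 1989, 215--224.

\bibitem{Voight}
J.~Voight, \emph{Quaternion algebras}, Graduate Texts in Mathematics 288, Springer, 2021.

\end{thebibliography}

\end{document}
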